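\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\g}{\mathbf g}
\newcommand{\h}{\mathbf h}
\newcommand{\D}{\mathbf D}
\newcommand{\R}{\mathbf R}
\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A breakdown criterion in all dimensions]{A local breakdown criterion for the Einstein vacuum equations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a vacuum spacetime of any dimension can be continued wherever the lapse, the gradient of its logarithm and the second fundamental form of a spacelike foliation stay bounded. The statement is local in space, and the foliation satisfies no gauge condition. This extends the Klainerman--Rodnianski breakdown criterion beyond dimension $3+1$. For constant mean curvature foliations we also remove the assumption on the lapse: the foliation continues as long as its second fundamental form is bounded.

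The proof follows the localisation scheme of Czimek \cite{Cz}, which combines scaling, a cover by harmonic charts and an extension across the boundary. We couple it with an interpolation inequality in spacetime. No parametrix is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Cauchy problem and spacelike foliations}

Let $d\ge3$. Smooth initial data for the Einstein vacuum equations $\mathbf{Ric}=0$ on a $d$-manifold $\Si$ have a unique maximal globally hyperbolic development $(\MM,\g)$, see \cite{CBG,Ri}. A \emph{breakdown criterion} names a quantity which must blow up when the evolution reaches the boundary of $\MM$.

We consider a region $[0,1)\times\Si\subset\MM$ such that each $\Si_t=\{t\}\times\Si$ is a spacelike Cauchy hypersurface, $\partial_t$ is future-directed, and
\begin{equation}\label{metric}
\g=-n^2dt^2+g_t .
\end{equation}
If $\Si$ is closed, the normal flow puts every spacelike foliation in this form. The unit normal and the second fundamental form are
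\[
T=n^{-1}\partial_t,\qquad k=-\frac1{2n}\partial_tg .
\]
The covariant derivative $\D T$ has the components $k$ and $\nabla\log n$. In vacuum, the lapse $n$ satisfies
\begin{equation}\label{lapse}
\partial_t(\mathrm{tr}\,k)=-\Delta n+|k|^2n .
\end{equation}
A \emph{CMC foliation} is one parametrised by $t=\mathrm{tr}\,k$.

\subsection{Breakdown criteria and the bounded $L^2$-curvature theorem}

Anderson \cite{An01} showed for $d=3$ that a CMC foliation continues as long as the spacetime curvature is bounded. The following theorem asks for one derivative less.

\begin{theorem}[Klainerman--Rodnianski \cite{KR}]\label{KR}
Let $d=3$, let $\Si$ be closed, and let $(\Si_t)_{t_0\le t<t_*}$ be a CMC foliation with $t_*<0$. If $|k|+|\nabla\log n|$ is bounded, then the foliation extends past $t_*$.
\end{theorem}

Wang \cite{Wa} weakened the hypothesis to $k,\nabla\log n\in L^1_tL^\infty$. Parlongue \cite{Pa} treated asymptotically flat maximal foliations, and Shao \cite{Sh} treated scalar and Maxwell fields. These results are analogues of the Beale--Kato--Majda criterion \cite{BKM}. All of them concern $d=3$, assume a CMC or maximal foliation, and include a hypothesis on $\nabla\log n$. In general dimension there are continuation criteria in a fixed gauge, for instance \cite{AM}, but they require bounds on spatial derivatives of $g_t$.

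There are three reasons for the restriction to $d=3$.
\begin{itemize}
\item The proofs use a Kirchhoff-type parametrix on null cones in dimension $3+1$.
\item A bound on $\D T$ controls the curvature in $L^2$. For $d=3$ this norm is subcritical, and for maximal foliations it controls the time of existence by the bounded $L^2$-curvature theorem \cite{KRS} and its localisation \cite{Cz}. (See \cite{CW} on the existence of such foliations.) For $d=4$ the norm is critical, and for $d\ge5$ it is supercritical.
\item For $d\ge4$ the Weyl tensor of the slices is not determined by the derivatives of $\D T$. The product of a time line with a Ricci-flat manifold has $\D T=0$ and may have arbitrarily large curvature.
\end{itemize}
To our knowledge it has been open whether Theorem \ref{KR} holds for any $d\ge4$, and whether the bound on $k$ alone suffices, even for $d=3$. We answer both questions affirmatively.

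\subsection{The local breakdown criterion}

\begin{theorem}[Local breakdown criterion]\label{main}
Let $d\ge3$, let $[0,1)\times\Si\subset\MM$ be as above, and let $U\subset\Si$ be open. Assume that $n$ and $|k|$ are bounded on $[0,1)\times U$, and that one of the following holds on the same set:
\begin{enumerate}
\item[(A)] $|\nabla\log n|$ is bounded;
\item[(B)] $|\Delta n|/n$ is bounded.
\end{enumerate}
Then for every compact $U'\subset U$, the set $[0,1)\times U'$ has compact closure in $\MM$.
\end{theorem}

Thus the spacetime continues past $t=1$ over $U$ as a smooth vacuum solution. Case (B) gives our second result.

\begin{theorem}[The second fundamental form controls CMC foliations]\label{cmc}
Let $d\ge3$, let $\Si$ be closed, and let $(\Si_t)_{t_0\le t<t_*}$ be a CMC foliation in $\MM$ with $t_*<0$. If $|k|$ is bounded, then the foliation extends smoothly past $t_*$.
\end{theorem}

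This is the counterpart for the Einstein equations of \v{S}e\v{s}um's theorem \cite{Se} that a Ricci flow continues as long as $\partial_tg$ is bounded.

\begin{remark}
For a maximal foliation, \eqref{lapse} reads $\Delta n=|k|^2n$. If $n$ is bounded, as in the asymptotically flat case, Theorem \ref{main} shows that breakdown occurs only at points near which $k$ is unbounded.
\end{remark}

\begin{remark}
Our hypotheses are uniform in time. We do not obtain the $L^1_tL^\infty$ version. For $d=3$, neither of Theorem \ref{cmc} and \cite{Wa} contains the other.
\end{remark}

\subsection{Overview of the proof}

Czimek \cite{Cz} reduces large data to small data by covering the slice with harmonic charts and rescaling. He then extends the data across the boundary of each chart, so that a theorem without boundary applies. We use these three operations as follows.

\begin{enumerate}
\item \textbf{Small data.} The tensor $F=\R(\cdot,\cdot,\cdot,T)$ is a spacetime derivative of the bounded tensor $\D T$. We integrate by parts in space \emph{and time}. This starts a chain of interpolation inequalities of the type used by Hamilton \cite[\S12]{Ha}, and it makes the energy estimate for high derivatives of the curvature linear.

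\item \textbf{Harmonic charts.} The tensor $F$ controls the Ricci curvature of a slice but not its Weyl curvature. We cover the slice by harmonic charts whose radii are adapted to its Ricci curvature, and obtain an $L^p$-bound for $\Rm$ which is linear in $\Ric$. The charts are found by the blow-up argument of Anderson \cite{An90} and Anderson--Cheeger \cite{AC}.

\item \textbf{Extension.} In case (B) we extend the Riemannian metric $n^2dt^2+g_t$ across a slice by reflection. The interior result on harmonic charts then applies, and it yields a gradient bound for $n$.

\item \textbf{Scaling.} Near each point of $\{1\}\times U$, the hypotheses rescale to small data.
\end{enumerate}

\subsection{Overview of the paper}
Section \ref{s2} collects notation and standard results. Section \ref{s3} contains Step (1), Section \ref{s4} contains Steps (2) and (3), and Section \ref{s5} contains Step (4). The theorems are proved in Section \ref{s6}.

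\section{Notations, definitions and prerequisites}\label{s2}

We write $e$ for the Euclidean metric and $B(x,r)$ for Euclidean balls. The connection and curvature of $\g$ are $\D$ and $\R$. Those of a Riemannian metric are $\nabla$, $\Rm$ and $\Ric$. The symbol $X*Y$ denotes a linear combination of contractions of $X\otimes Y$. Spacetime tensors are measured with
\[
\h=\g+2T\otimes T=n^2dt^2+g_t .
\]
The metrics $\g$ and $\h$ have the same volume form, and
\[
|\D\h|\lesssim|\D T|\lesssim|k|+|\nabla\log n| .
\]

\begin{definition}
Let $\CC=[-2,0)\times B(0,2)$. A smooth vacuum metric of the form \eqref{metric} on $\CC$ is \emph{$\ep$-small} if
\[
|n-1|+|g_t-e|+|k|\le\ep\quad\text{on }\CC .
\]
\end{definition}

We always take $\ep\le1/100$. We use the Harnack inequality and the interior $C^{1,\alpha}$- and $W^{2,q}$-estimates \cite[Theorems 8.20, 8.32, 9.11]{GT}. We also use the following estimate \cite{Me}. Let $2\le q<\infty$, and let $B'\Subset B$ be balls. If $|\gamma-e|$ is small depending on $q$ and the dimension, then
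\begin{equation}\label{meyers}
\|\nabla u\|_{L^q(B')}\lesssim\|\Delta_\gamma u\|_{W^{-1,q}(B)}+\|u\|_{L^q(B)} .
\end{equation}

The next lemma is obtained by lifting radial segments.

\begin{lemma}[John \cite{Jo}]\label{john}
Let $\Phi:B(x,r)\to\mathbb R^N$ be a $C^1$ map, with $B(x,r)\subset\mathbb R^N$, whose differential has all singular values in $[L^{-1},L]$. Then there is an $L$-Lipschitz $C^1$ map $\Psi:B(\Phi(x),r/L)\to B(x,r)$ such that $\Phi\circ\Psi=\mathrm{id}$, and $\Psi\circ\Phi=\mathrm{id}$ on $B(x,r/L^2)$.
\end{lemma}

We use classical local existence in the following form.

\begin{theorem}[Local existence]\label{lwp}
There are $m_0$ and $\ep_0>0$, depending only on $d$, with the following property. Let $\iota$ embed $\overline{B(0,6)}$ as an acausal spacelike hypersurface in a maximal globally hyperbolic development $\MM$. Suppose that the induced data satisfy
\[
\|\bar g-e\|_{C^{m_0+1}}+\|\bar k\|_{C^{m_0}}\le\ep_0 .
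\]
Then the future domain of dependence of $\iota(\overline{B(0,4)})$ has compact closure in $\MM$.
\end{theorem}

Indeed, Cauchy stability near Minkowski space in wave coordinates gives a development of the data in which this domain of dependence is relatively compact \cite{Ri}. The hypersurface is part of a spacelike Cauchy hypersurface of $\MM$ by \cite{BS}, so this development embeds in $\MM$ by maximality \cite{CBG}.

\section{The curvature estimate for small data}\label{s3}

\begin{proposition}\label{small}
For every integer $\ell\ge0$ there is $\ep=\ep(d,\ell)>0$ such that the following holds. If $\g$ is $\ep$-small on $\CC$ and $|\nabla\log n|\le1$, then $\R,\D\R,\dots,\D^\ell\R$ are bounded on $[-1/4,0)\times B(0,1/4)$.
\end{proposition}

The proof uses a Riemannian inequality, which is proved in Section \ref{s4}.

\begin{proposition}\label{CZ}
Let $d<p<\infty$. There are $\ep,C>0$, depending only on $d$ and $p$, such that the following holds. Let $g$ be a smooth metric on $B(0,2)\subset\mathbb R^d$ with $|g-e|\le\ep$. Let $\varphi\ge0$ be $1$-Lipschitz and vanish outside $B(0,1)$. Then
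\[
\int\varphi^{2p}|\Rm|^p\le C\int\varphi^{2p}|\Ric|^p+C .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{small}]
Fix an integer $m$ with $2m+1>d(\ell+2)$, and put $p=2m+2$. Take $\ep$ from Proposition \ref{CZ}. For $-1/4\le t<0$ set
\[
\varphi=\big(\tfrac12-|x|-2t\big)_+,\qquad w=\varphi^{2p},\qquad \R_j=\D^j\R,\qquad v_j=|\R_j|^{1/(j+1)} .
\]
Let $\iint$ denote integration over $[-1/4,t]\times B(0,1)$, and define
\[
I_j=\iint wv_j^p,\qquad S_j(t)=\int_{\Si_t}wv_j^{p-1},\qquad E(t)=\int_{\Si_t}w|\R_m|^2 .
\]
These quantities are finite for $t<0$, and $I_m\lesssim\int_{-1/4}^tE$. Constants below may depend on $d$, $m$, $S_j(-1/4)$ and $E(-1/4)$, but not on $t$. On $\{\varphi>0\}$ we have
\[
|\D w|\lesssim w\varphi^{-1},\qquad |\D T|+|\D\h|\lesssim1\le\varphi^{-1},\qquad \iint w\varphi^{-p}\lesssim1 .
\]
After division by $w$, each bulk integrand below is a monomial of degree $p$ in the $v_j$ and $\varphi^{-1}$. Such monomials are estimated by Young's inequality.

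\medskip\noindent\textbf{Step 1: traces.}
Let $0\le j\le m-1$. Apply the divergence theorem to the vector field $w|\R_j|^{(p-1)/(j+1)}T$, noting that the exponent exceeds $1$. For every $\delta>0$,
\begin{equation}\label{trace}
S_j(t)\le C+C\iint w\big(v_j^{p-j-2}v_{j+1}^{j+2}+\varphi^{-1}v_j^{p-1}\big)\le\delta I_j+C_\delta(1+I_{j+1}) .
\end{equation}

\medskip\noindent\textbf{Step 2: integration by parts in spacetime.}
Let $X$ be a tensor, and let $Y$ be either $\D X$ or the antisymmetrisation of $\D X$ in its first two indices. Then $\h(\D X,Y)$ is a fixed positive multiple of $|Y|^2$. For $s\ge2$, apply the divergence theorem to
\[
Z^\alpha=w|Y|^{s-2}\h^{\alpha\beta}\h(X,Y_{\beta\,\cdot}) .
\]
This gives
\begin{equation}\label{ibp}
\begin{split}
\iint w|Y|^s\lesssim{}&\iint w|X||Y|^{s-2}\big(|\D Y|+\varphi^{-1}|Y|\big)\\
&+\int_{\Si_{-1/4}\cup\Si_t}w|X||Y|^{s-1} .
\end{split}
\end{equation}

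\medskip\noindent\textbf{Step 3: the bound $I_0\le C(1+I_1)$.}
Let
\[
F_{\alpha\beta\gamma}=\D_\alpha\D_\beta T_\gamma-\D_\beta\D_\alpha T_\gamma .
\]
Up to sign, this is $\R_{\alpha\beta\gamma\delta}T^\delta$. Hence $|F|\lesssim v_0$ and $|\D F|\lesssim v_1^2+v_0$. The Gauss equation and $\mathbf{Ric}=0$ give
\[
|\Ric(g_t)|\lesssim|F|+|k|^2,\qquad |\R|\lesssim|\Rm(g_t)|+|F|+|k|^2 .
\]
Apply Proposition \ref{CZ} on each slice and integrate in time. We obtain
\[
I_0\le C+C\iint w|F|^p .
\]
Now use \eqref{ibp} with $X=\D T$, $Y=F$ and $s=p$. Since $|X|\lesssim1$,
\[
I_0\le C+C\iint w\big(v_0^{p-2}v_1^2+\varphi^{-1}v_0^{p-1}\big)+CS_0(t) .
\]
By Young's inequality and \eqref{trace}, the right-hand side is at most $C\delta I_0+C_\delta(1+I_1)$. Taking $\delta$ small proves the bound.

\medskip\noindent\textbf{Step 4: the bound $I_j\le C(1+I_{j+1})$ for $1\le j\le m-1$.}
We argue by induction on $j$. Use \eqref{ibp} with $X=\R_{j-1}$, $Y=\R_j$ and $s=p/(j+1)\ge2$. This gives
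\[
\begin{split}
I_j\le{}&C+C\iint wv_{j-1}^j\big(v_j^{p-2j-2}v_{j+1}^{j+2}+\varphi^{-1}v_j^{p-j-1}\big)\\
&+C\int_{\Si_t}wv_{j-1}^jv_j^{p-j-1} .
\end{split}
\]
The bulk integral is at most $\delta(I_{j-1}+I_j)+C_\delta(1+I_{j+1})$. The slice integral is at most $\delta S_{j-1}(t)+C_\delta S_j(t)$. Apply \eqref{trace} to $S_{j-1}$ with parameter $1$, and to $S_j$ with parameter $\delta/C_\delta$. The result is
\[
I_j\le C\delta(I_{j-1}+I_j)+C'_\delta(1+I_{j+1}) .
\]
By the induction hypothesis $I_{j-1}\le C(1+I_j)$, so the first term is absorbed for small $\delta$. Steps 3 and 4 together give
\begin{equation}\label{chain}
\sum_{j=0}^mI_j\le C+C\int_{-1/4}^tE .
\end{equation}

\medskip\noindent\textbf{Step 5: the energy estimate.}
In vacuum, the Bianchi identities imply $\Box\R=\R*\R$. Commuting with $\D$, we find that $V=\R_{m-1}$ satisfies
\[
\Box V=\sum_{a+b=m-1}\R_a*\R_b .
\]
The tensor
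\[
Q_{\alpha\beta}=\h(\D_\alpha V,\D_\beta V)-\tfrac12\g_{\alpha\beta}\,\g^{\mu\nu}\h(\D_\mu V,\D_\nu V)
\]
is nonnegative on pairs of future-directed causal vectors, and $Q(T,T)=\frac12|\R_m|^2$. Moreover,
\[
|\D^\alpha(Q_{\alpha\beta}T^\beta)|\lesssim\big(|\Box V|+|\R||V|+|\D V|\big)|\D V|\lesssim\sum_{j=0}^mv_j^p .
\]
On $\{\varphi>0\}$ the gradient of $\varphi$ is timelike and future-directed almost everywhere, so $Q(\D w,T)\ge0$. This term therefore has the favourable sign in the divergence theorem for $wQ_{\alpha\beta}T^\beta$. Using \eqref{chain},
\[
E(t)\le E(-1/4)+C\sum_{j=0}^mI_j\le C+C\int_{-1/4}^tE .
\]
By Gr\"onwall's inequality, $E$ is bounded on $[-1/4,0)$. By \eqref{chain} and \eqref{trace}, so are $I_0,\dots,I_m$ and $S_0,\dots,S_{m-1}$.

\medskip\noindent\textbf{Step 6: pointwise bounds.}
We have $\varphi\ge1/4$ for $|x|\le1/4$, and $\ell+1\le m-1$. Put $s=(p-1)/(\ell+2)>d$. The bounds on the $S_j$ show that $|\R_j|$ is bounded in $L^s(B(0,1/4))$ for $j\le\ell+1$, uniformly in $t$. Since
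\[
\big|\nabla|\R_j|\big|\lesssim|\R_{j+1}|+|\R_j| ,
\]
the Sobolev embedding for scalar functions bounds $|\R_j|$ for $j\le\ell$.
\end{proof}

\section{Construction of harmonic coordinate systems}\label{s4}

In this section we first construct harmonic coordinates under a weak bound on the Ricci curvature. We then use them to prove Proposition \ref{CZ} and to estimate the lapse.

\subsection{Regular balls}
Fix a dimension $N\ge3$ and $N<q<\infty$, and let $q'$ be the dual exponent. Let $\gamma$ be a Lipschitz metric on a ball $B\subset\mathbb R^N$ with $|\gamma-e|\le1/100$. Its Lipschitz constant will not enter any estimate. The Ricci tensor of $\gamma$ is a distribution, and we set
\[
\|\Ric\|_{-1,q}=\sup\big\{\langle\Ric,\psi\rangle:\ \|\nabla\psi\|_{L^{q'}}\le1\big\} .
\]
Here $\psi$ ranges over compactly supported symmetric $2$-tensors, and $\nabla$ is the connection of $\gamma$. Rescaling a ball of radius $r$ to unit size multiplies this norm by $r^{1-N/q}$. By Kato's inequality $|\nabla|\psi||\le|\nabla\psi|$, the Sobolev and trace inequalities hold for $\psi$ with uniform constants.

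Harmonic functions of $\gamma$ lie in $W^{2,s}_{\rm loc}$ for all $s<\infty$. If $y^1,\dots,y^N$ are harmonic and $G^{ab}=\langle dy^a,dy^b\rangle_\gamma$, then Bochner's formula
\begin{equation}\label{bochner}
\tfrac12\Delta G^{ab}=\langle\nabla^2y^a,\nabla^2y^b\rangle+\Ric(\nabla y^a,\nabla y^b)
\end{equation}
holds weakly, as one sees by mollification.

\begin{definition}
A ball $B(x,r)\subset B$ is \emph{regular} if it carries harmonic functions $y=(y^1,\dots,y^N)$ such that
\[
|G-I|\le\tfrac1{10},\qquad r^{1-N/q}\|\nabla G\|_{L^q(B(x,r))}\le1 .
\]
\end{definition}

A ball contained in a regular ball is regular. By Lemma \ref{john}, $y$ defines a chart with range $B(y(x),r/2)$ whose domain contains $B(x,r/4)$. In this chart the inverse metric is $G$. Hence $|\nabla^2y|\lesssim|\nabla G|$, and the Laplacian is $G^{ab}\partial_a\partial_b$.

Every sufficiently small ball $B(x,r)$ is regular. To see this, let $y$ be harmonic with the coordinate functions as boundary values. After rescaling to unit size, $\gamma$ has Lipschitz constant $O(r)$, and so $y$ differs from the identity by $O(r)$ in $W^{2,q}$.

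\begin{lemma}\label{harm}
There are $\ep>0$ and $0<\rho\le1/2$, depending only on $N$ and $q$, such that the following holds. If $|\gamma-e|\le\ep$ and $\|\Ric\|_{-1,q}\le\ep$ on $B(0,1)$, then $B(0,\rho)$ is regular.
\end{lemma}

\begin{proof}
Suppose that the statement fails for metrics $\gamma_j$ with $\ep_j,\rho_j\to0$. Let $r_j(x)$ be the supremum of the radii of regular balls centred at $x$. This function is positive and $1$-Lipschitz, and $r_j(0)\le\rho_j$. Let $x_j$ minimise $r_j(x)/(\frac12-|x|)$ on $B(0,1/2)$. The minimum tends to $0$, and $r_j\ge r_j(x_j)/2$ on the ball of radius $(\frac12-|x_j|)/2$ about $x_j$.

Rescale about $x_j$ so that $r_j(x_j)=1$. For large $j$ we obtain metrics on $B(0,10)$ with the following properties:
\begin{itemize}
\item $\gamma_j\to e$ uniformly, and $\|\Ric(\gamma_j)\|_{-1,q}\to0$;
\item every ball of radius $1/3$ centred in $B(0,9)$ is regular;
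\item $B(0,2)$ is not regular.
\end{itemize}

Let $y_j$ be $\gamma_j$-harmonic on $B(0,8)$, with the coordinate functions as boundary values. Then $y_j$ is uniformly bounded and converges to the identity in $H^1$. Apply the interior $W^{2,q}$-estimate in the charts of the regular balls. This gives
\[
\|\nabla y_j\|_{L^\infty(B(0,6))}+\|\nabla^2y_j\|_{L^q(B(0,6))}\le C .
\]
So the matrices $G_j$ associated with $y_j$ are bounded in $W^{1,q}(B(0,6))$ and tend to $I$ in $L^1$. They therefore tend to $I$ uniformly and weakly in $W^{1,q}$.

Let $\chi$ be a function supported in $B(0,6)$. Since $q>N$, the H\"older and Sobolev inequalities give
\[
\|\nabla(\chi\,dy_j^a\otimes dy_j^b)\|_{L^{q'}}\lesssim\|\nabla\chi\|_{L^{q'}} .
\]
Hence the Ricci term in \eqref{bochner} tends to $0$ in $W^{-1,q}(B(0,6))$. Now test \eqref{bochner}, with $a=b$, against a fixed cut-off function. It follows that $\nabla^2y_j\to0$ in $L^2(B(0,5))$, and so in $L^s(B(0,5))$ for every $s<q$.

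Put $\tilde q=qN/(q+N)$. Then $1<\tilde q<q/2$ and $L^{\tilde q}\subset W^{-1,q}$. Thus both terms on the right of \eqref{bochner} tend to $0$ in $W^{-1,q}(B(0,5))$. By \eqref{meyers}, $\nabla G_j\to0$ in $L^q(B(0,2))$. So $B(0,2)$ is regular for large $j$, a contradiction.
\end{proof}

\subsection{A cover adapted to the Ricci curvature}

\begin{proof}[Proof of Proposition \ref{CZ}]
We use Lemma \ref{harm} with $N=d$ and $q=2p$. On the unit ball, the Sobolev inequality gives $\|\Ric\|_{-1,q}\lesssim\|\Ric\|_{L^d}$. By scaling, there is $\ep'>0$ such that $B(x,\rho r)$ is regular whenever
\begin{equation}\label{ricsmall}
r\|\Ric\|_{L^d(B(x,r))}\le\ep' .
\end{equation}
In the corresponding chart, \eqref{bochner} reads
\[
G^{ab}\partial_a\partial_bG^{ij}=2\Ric^{ij}+O(|\partial G|^2) ,
\]
and $\partial G$ is controlled in $L^{2p}$. The interior $W^{2,p}$-estimate therefore gives
\begin{equation}\label{local}
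\int_{B(x,\rho r/8)}|\Rm|^p\le C\int_{B(x,\rho r)}|\Ric|^p+Cr^{d-2p} .
\end{equation}

For $x\in\Omega=\{\varphi>0\}$, let $r(x)$ be the largest $r\le\varphi(x)/2$ which satisfies \eqref{ricsmall}. If $|x-x'|<r(x)$, then the radius $r(x)-|x-x'|$ is admissible at $x'$. So $r$ is positive and $1$-Lipschitz. By Fubini's theorem, for $f\ge0$ and $0<\sigma\le1/2$,
\[
\int_\Omega r(x)^{-d}\Big(\int_{B(x,\sigma r(x))}f\Big)dx\ \simeq\ \int_\Omega f ,
\]
with constants depending only on $d$ and $\sigma$. On $B(x,r(x))$ the function $\varphi$ is comparable to $\varphi(x)$. Multiply \eqref{local} by $\varphi(x)^{2p}r(x)^{-d}$ and integrate over $\Omega$. We obtain
\[
\int\varphi^{2p}|\Rm|^p\lesssim\int\varphi^{2p}|\Ric|^p+\int_\Omega(\varphi/r)^{2p} .
\]

At each point, either $r=\varphi/2$ or equality holds in \eqref{ricsmall}. Hence, with $M$ the Hardy--Littlewood maximal operator,
\[
(\varphi/r)^2\lesssim1+\big(M(|\varphi^2\Ric|^d)\big)^{1/d} .
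\]
Since $p>d$, the operator $M$ is bounded on $L^{p/d}$. This bounds the last integral as required.
\end{proof}

\subsection{Extension across a slice and the gradient of the lapse}

\begin{proposition}\label{grad}
Let $q=2(d+1)$. There are $\ep,C>0$, depending only on $d$, such that the following holds. Suppose that $\g$ is $\ep$-small on $\CC$ and that
\begin{equation}\label{smallB}
\sup_t\|\nabla\log n\|_{L^q(B(0,2))}+\sup_\CC|\Delta n|\le\ep .
\end{equation}
Then $|\nabla\log n|\le C$ on $(-1,0)\times B(0,1)$.
\end{proposition}

\begin{proof}
Let $A$ be the difference between the connections of $\h$ and $\g$. Then $|A|\lesssim|k|+|\nabla\log n|$. Also $A^\gamma_{\gamma\beta}=0$, because the volume forms agree. Since $\g$ is Ricci-flat,
\begin{equation}\label{richat}
\Ric(\h)=\operatorname{div}_\h A+A*A .
\end{equation}

Fix $o=(t_1,x_1)\in(-1,0)\times B(0,1)$. Let $\gamma$ be the metric which equals $\h$ for $t\le t_1$ and is invariant under $t\mapsto2t_1-t$. It is Lipschitz on the unit ball about $o$ in $\mathbb R^{d+1}$, and $|\gamma-e|\lesssim\ep$.

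We estimate its Ricci tensor. Off $\Si_{t_1}$ it is given by \eqref{richat} and its reflection. On $\Si_{t_1}$ it has a singular part, whose density is
\[
[\Gamma^0_{\alpha\beta}]-\delta^0_\alpha[\Gamma^\mu_{\mu\beta}] ,
\]
where brackets denote jumps. Only $t$-derivatives of the metric jump, and $\partial_tn$ cancels in this expression. So the density is $O(|k|)$. Integrating \eqref{richat} by parts on each side of the slice, we get
\[
|\langle\Ric(\gamma),\psi\rangle|\lesssim\int\big(|A||\nabla\psi|+|A|^2|\psi|\big)+\int_{\Si_{t_1}}\big(|A|+|k|\big)|\psi| .
\]
The $L^q$-norm of $A$ on every slice is $O(\ep)$, and $q>d+1$. The Sobolev and trace inequalities therefore give $\|\Ric(\gamma)\|_{-1,q}\lesssim\ep$.

For small $\ep$, Lemma \ref{harm} with $N=d+1$ shows that $B(o,\rho)$ is regular. Let $y^0,\dots,y^d$ be the harmonic functions on it. After a linear change of $y$, bounded together with its inverse, we may assume that $G=I$ and $\nabla y^0=T$ at $o$.

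The vector field $T=n^{-1}\partial_t$ is continuous across $\Si_{t_1}$, and $|\nabla T|\lesssim|k|+|\nabla\log n|$ on each side. Hence both $G^{ab}$ and $Ty^a$ are bounded in $W^{1,q}\subset C^{1/2}$ on $B(o,\rho)$. On $\Si_{t_1}$ we have
\[
\langle dy^i,dy^j\rangle_{g_{t_1}}=G^{ij}-(Ty^i)(Ty^j),\qquad 1\le i,j\le d .
\]
This matrix is bounded in $C^{1/2}$ and equals $I$ at $o$. By Lemma \ref{john}, the functions $y^1,\dots,y^d$ form a chart of $\Si_{t_1}$ about $o$. Its size, and the $C^{1/2}$-norm of $g_{t_1}$ in it, are controlled by $d$ alone.

In this chart $n$ is a bounded weak solution of
\[
\partial_i\big(\sqrt{\det g}\,g^{ij}\partial_jn\big)=\sqrt{\det g}\,\Delta n ,
\]
and the right-hand side is bounded. The interior $C^{1,\alpha}$-estimate gives $|\nabla n|(o)\le C$.
\end{proof}

\section{The scaling to small data}\label{s5}

\begin{lemma}\label{scale}
Assume the hypotheses of Theorem \ref{main}. Let $x_0\in U$ and $\ep>0$. There are $t_1<1$, a neighbourhood $V$ of $x_0$ and $\lambda>0$ with the following property. After a change of spatial coordinates sending $x_0$ to $0$ and a reparametrisation of $t$, the region $[t_1,1)\times V$ becomes $\CC$, and $\lambda^{-2}\g$ is $\ep$-small on it. The rescaled metric satisfies $|\nabla\log n|\le\ep$ in case (A), and \eqref{smallB} in case (B).
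\end{lemma}

\begin{proof}
Since $n|k|$ is bounded, $g_t$ converges locally uniformly on $U$, as $t\to1$, to a continuous Riemannian metric. Choose coordinates centred at $x_0$ in which the limit equals $e$ at the origin. Then $|g_t-e|\to0$ as $(t,x)\to(1,0)$.

Let $q=2(d+1)$. We claim that for some $r_0>0$ and all $t$ near $1$,
\[
\|\nabla\log n\|_{L^q(B(0,r_0))}\le C .
\]
In case (A) this is clear. In case (B), choose $r_0$ so that \eqref{meyers} applies on $B(0,4r_0)$. The lapse is a positive solution of $\Delta n=cn$ with $c$ bounded. The Harnack inequality and \eqref{meyers} then give the claim. By Morrey's inequality, in both cases
\begin{equation}\label{morrey}
|\log n(t,x)-\log n(t,0)|\le C|x|^{1-d/q} .
\end{equation}

Replace $t$ by the proper time $s=\int_0^tn(t',0)\,dt'$. Its limit $s_*$ as $t\to1$ is finite, because $n$ is bounded. The new lapse is $n(t,x)/n(t,0)$, while $k$, $\nabla\log n$ and $\Delta n/n$ are unchanged. Put
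\[
(s,x)=(s_*+\lambda t',\lambda x'),\qquad (t',x')\in\CC ,
\]
and divide the metric by $\lambda^2$. This multiplies $|k|$ and $|\nabla\log n|$ by $\lambda$, the spatial $L^q$-norm of $\nabla\log n$ by $\lambda^{1-d/q}$, and $\Delta n/n$ by $\lambda^2$. By \eqref{morrey}, the lapse tends to $1$ uniformly as $\lambda\to0$, and the spatial metric tends to $e$. So every sufficiently small $\lambda$ works.
\end{proof}

\section{The conclusion of the proofs}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $x_0\in U$. In case (B), Lemma \ref{scale} and Proposition \ref{grad} show that $|\nabla\log n|$ is bounded on $[0,1)\times V$ for some neighbourhood $V$ of $x_0$. So we may assume (A).

Apply Lemma \ref{scale} and Proposition \ref{small} with $\ell=m_0+1$, where $m_0$ is given by Theorem \ref{lwp}. Then rescale once more about $(0,0)$ by a small factor $\delta$. We obtain a cylinder $(-20,0)\times B(0,20)$ on which
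\[
|n-1|+|g_t-e|\le\tfrac1{100},\qquad |\D T|\le C\delta,\qquad \sum_{j\le m_0+1}|\D^j\R|\le C\delta^2 .
\]
The slices $\Si_t$ need not be uniformly smooth, so we apply local existence on another hypersurface.

Let $o=(-1,0)$. Identify $T^\perp$ at $o$ isometrically with $\mathbb R^d$, and put $\iota(v)=\exp_o(v)$ for $|v|<10$. Along these geodesics, the components of $T$ in a parallel frame change by $O(\delta)$. So the geodesics exist and stay in $\{|t+1|\le C\delta,\ |x|\le11\}$. By the Jacobi equation, $\g$ in normal coordinates at $o$ is $O(\delta^2)$-close in $C^{m_0+1}$ to the Minkowski metric near this disc. Hence the data induced by $\iota$ satisfy the smallness condition of Theorem \ref{lwp}, and the tangent planes of $\iota$ are $O(\delta)$-close to $T^\perp$.

Lemma \ref{john} applies to $x\circ\iota$ with $L=1.1$. It shows that $\iota$ embeds $\overline{B(0,6)}$ into a graph $t=f(x)$ over $B(0,9)$, where
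\[
|f+1|+|\partial f|\le C\delta .
\]
Causal curves in the cylinder satisfy $|dx/dt|\le1.1$, so $t-f(x)$ is strictly monotone along them. This has two consequences.
\begin{itemize}
\item A future-directed causal curve starting on $\iota(\overline{B(0,6)})$ cannot meet that set again before it reaches the Cauchy hypersurface $t=-1/2$. It cannot do so afterwards either. So $\iota(\overline{B(0,6)})$ is acausal in $\MM$.
\item A past-inextendible causal curve starting in $[-1/2,0)\times B(0,1)$ meets the graph at a point with $|x|<3$. Such a point lies in $\iota(B(0,4))$.
\end{itemize}
By Theorem \ref{lwp}, the set $[-1/2,0)\times B(0,1)$ has compact closure in $\MM$.

In the original coordinates, this says that $[0,1)\times V'$ has compact closure for some neighbourhood $V'$ of $x_0$. Finitely many such neighbourhoods cover $U'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cmc}]
Let $K=\sup|k|$. By \eqref{lapse} we have $\Delta n=|k|^2n-1$, and also $|k|^2\ge t^2/d$. The maximum principle gives
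\[
K^{-2}\le n\le d/t_*^2,\qquad |\Delta n|/n\le2K^2 .
\]
So case (B) of Theorem \ref{main} applies with $U=\Si$, after an affine change of $t$. The foliated region therefore has compact closure in $\MM$. The proof above also shows that $|\nabla\log n|$ is bounded.

Fix a smooth Riemannian metric on $\MM$, and let $\nu$ be the length of $T$ in that metric. Along a normal curve with proper time $s$, the equation $\D_TT=\nabla\log n$ gives
\[
\Big|\frac{d}{ds}\log\nu\Big|\le C(\nu+1) .
\]
The integral $\int\nu\,ds$ is the Riemannian length of the curve. It is uniformly bounded for causal curves in a compact subset of a globally hyperbolic spacetime. Hence $\nu$ is bounded.

In a smooth splitting $\MM=\mathbb R\times\Si$, the slices are thus uniformly spacelike graphs with bounded second fundamental form. They are bounded in $C^{1,1}$, and then in $C^\infty$ by Schauder estimates for the mean curvature equation. Being monotone in $t$, they converge smoothly to a spacelike Cauchy hypersurface of mean curvature $t_*$.

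On this hypersurface the operator $-\Delta+|k|^2$ is invertible, because $t_*\ne0$. The implicit function theorem gives a smooth family of hypersurfaces of mean curvature $t$, for $t$ near $t_*$. By local uniqueness, this family agrees with the given one for $t<t_*$. Its lapse is positive by the maximum principle, so it extends the foliation.
\end{proof}

\end{document}
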